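\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\Res}{\operatorname{Res}}
\numberwithin{equation}{section}

\begin{document}

\title{Simultaneous rescaling limits of complex rational maps}
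\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which sets of rational maps can occur together as rescaling limits of one sequence of complex rational maps of a fixed degree. They are the sets in which, with finitely many exceptions, every member is hyperbolic, is postcritically finite, and is a composition of bicritical maps of bounded degree having a cyclic rotation with a bounded number of critical values. In particular, there is a single sequence whose rescaling limits include every hyperbolic postcritically finite quadratic rational map.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Rat_d$ be the space of complex rational maps of degree $d\ge2$, and let $(f_n)$ be a sequence in it. Convergence of rational maps will mean locally uniform convergence outside a finite subset of $\bP^1(\bC)$. A sequence $(M_n)$ of M\"obius maps is a \emph{rescaling} for $(f_n)$, of \emph{period} $q$ and with \emph{rescaling limit} $g$, if
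\[
 M_n^{-1}\circ f_n^q\circ M_n\to g,\qquad \deg g\ge2,
\]
and no subsequence of $M_n^{-1}\circ f_n^\ell\circ M_n$ has a non-constant limit for $0<\ell<q$.\footnote{The last condition says that $g$ is a first return map, so that iterates of a limit are not counted as new limits. It can always be arranged by passing to a subsequence and decreasing $q$.} Two rescalings $(M_n)$ and $(L_n)$ are \emph{dynamically independent} if, for every $\ell\ge0$, no subsequence of $L_n^{-1}\circ f_n^\ell\circ M_n$ has a non-constant limit. Rescaling limits describe the dynamics that survives at small scales when $(f_n)$ diverges in moduli space.

In \cite{Kiwi}, Kiwi related rescalings to type II cycles in the Berkovich projective line. He proved that at most $2d-2$ independent rescalings have limits which are not postcritically finite (PCF), and he described all the limits when $d=2$. He also gave sequences with infinitely many monomial limits, and asked whether the number of independent non-monomial limits is bounded in terms of $d$ (see \cite[Question 1.1]{AC}). Arfeux and Cui \cite{AC} showed that it is not, using the self-grafting of Cui and Peng \cite{CP}. Luo \cite{Luo} then constructed a single sequence with infinitely many non-monomial limits. In \cite{FG}, Favre and Gong extended Kiwi's finiteness theorem to limits defined over non-archimedean fields.

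The limits in the above examples are produced by a surgery and are not prescribed in advance. This leaves open the realization problem behind Kiwi's question: \emph{which sets of rational maps can occur together as rescaling limits of one sequence?} We solve this problem.

A rational map is \emph{bicritical} if it has exactly two critical points. A PCF map is hyperbolic if and only if every critical orbit falls into a cycle containing a critical point. For an integer $D\ge2$, let $\cB_D$ be the set of conjugacy classes of hyperbolic PCF maps
\[
 g=B_r\circ\cdots\circ B_1,\qquad r\ge1,
\]
where each $B_i$ is bicritical of degree at most $D$, and at least one of the cyclic rotations $B_{i-1}\circ\cdots\circ B_1\circ B_r\circ\cdots\circ B_i$ has at most $D$ critical values. There is no bound on $r$ or on the size of the postcritical set.

Our principal result is that all of $\cB_D$ can be realized at once.

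\begin{thm}\label{thm:real}
Let $D\ge2$, and let $\cE$ be a finite set of rational maps of degree at least $2$. Then there are $d$ and a sequence in $\Rat_d$ having every member of $\cB_D\cup\cE$ as a rescaling limit. The rescalings can be chosen pairwise dynamically independent, with each member of $\cB_D$ occurring infinitely many times.
\end{thm}

Every quadratic rational map is bicritical. Hence there is one sequence whose rescaling limits include all hyperbolic PCF quadratic rational maps, among them $z^2+c$ for the center $c$ of every hyperbolic component of the Mandelbrot set.

Our second result goes in the opposite direction. Postcritical finiteness in it is Kiwi's theorem, and hyperbolicity follows from a variant of his argument. The bound on critical values holds with no exceptions (Proposition \ref{prop:cv}).

\begin{thm}\label{thm:obs}
For every sequence in $\Rat_d$, all but finitely many conjugacy classes of its rescaling limits belong to $\cB_{2d-1}$.
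\end{thm}

Together, the two theorems give the classification.

\begin{thm}\label{thm:class}
Let $\cG$ be a set of conjugacy classes of rational maps of degree at least $2$. There is a sequence of rational maps of a fixed degree having all members of $\cG$ as rescaling limits if and only if $\cG\setminus\cB_D$ is finite for some $D$.
\end{thm}

If the degrees in $\cG$ are bounded, the criterion says that all but finitely many members are hyperbolic PCF compositions of bicritical maps. For instance, in contrast to the quadratic case, a sequence has only finitely many non-conjugate limits which are cubic polynomials with two distinct finite critical points. We do not determine the least $d$ for which a given $\cG$ occurs.

The proof of Theorem \ref{thm:real} uses a family of rational functions over the Puiseux series with finitely many free values $v_i$. To create a type II cycle with a prescribed return map, we fix some terms of the expansions of the $v_i$. The orbit of each $v_i$ then follows the new cycle for a while, after which we lead it away so that $v_i$ can be used again. This is in the spirit of self-grafting \cite{CP} and of Benedetto's successive perturbations \cite{Ben02}. The additional difficulty is that a fixed number of parameters must produce compositions of arbitrary length with exactly prescribed factors.

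\subsection*{Organization of this paper}
Section \ref{sec:back} recalls the results we use. In Section \ref{sec:cyclic}, we put members of $\cB_D$ in a normal form and prove its infinitesimal rigidity. In Section \ref{sec:family}, we define the family and the basic operations on its parameters. Theorems \ref{thm:real} and \ref{thm:obs} are proved in Sections \ref{sec:real} and \ref{sec:obs}, respectively.

\section{Background}\label{sec:back}

\subsection{Berkovich projective line and tangent maps}
Let $\bL$ be the completed field of complex Puiseux series in $t$, and let $\sP^1$ be the Berkovich projective line over $\bL$; see \cite{BR,Ben19}. For a direction $\vec v$ at a type II point, $U(\vec v)$ denotes the corresponding open disk. Let $f\in\bL(z)$ be non-constant.

At a type II point $\xi$, the tangent map $f_*$ is a complex rational map of degree $\deg_\xi f$. If M\"obius maps $M,M'$ send the Gauss point to $\xi,\xi'$, then $M'^{-1}\circ f\circ M$ has non-constant reduction if and only if $f(\xi)=\xi'$, and this reduction then represents the tangent map. The image $f(U(\vec v))$ is either $U(f_*\vec v)$ or $\sP^1$, and $\vec v$ is called \emph{good} or \emph{bad} accordingly. In the good case, the degree of $f$ on $U(\vec v)$ is the multiplicity of $f_*$ at $\vec v$.

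The following holds because the residue characteristic is $0$; see \cite{Faber} and \cite[\S4]{Kiwi}.

\begin{fact}\label{fact:tame}
If $\vec v$ is a critical point of $f_*$, then $U(\vec v)$ contains a classical critical point of $f$. If $U(f_*\vec v)$ contains no classical critical value of $f$, then $f$ maps $U(\vec v)$ bijectively onto $U(f_*\vec v)$.
\end{fact}

The next fact comes from the Laurent expansion of $f$ on an annulus; compare the persistence lemmas in \cite{Rumely}.

\begin{fact}\label{fact:arc}
If $f$ fixes a type II point and $f_*$ fixes a direction there with multiplier $\lambda\ne0$, then $f$ fixes pointwise an arc in that direction, with local degree $1$ in its interior. Along any such arc, the multiplier of the tangent map at type II points is $\lambda$ in the forward direction and $\lambda^{-1}$ in the backward direction.
\end{fact}

\subsection{Rescalings and type II cycles}
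If a type II point $\xi$ has exact period $q$, its \emph{return map} is the tangent map of $f^q$ at $\xi$. The cycle is \emph{repelling} if the return map has degree at least $2$. Such a cycle lies in the Berkovich Julia set.

\begin{fact}[{Kiwi \cite[Theorem 1, \S\S3--4, and Proposition 6.1]{Kiwi}}]\label{fact:kiwi}
Suppose that a sequence in $\Rat_d$ has rescalings of periods $q_1,\dots,q_N$ with limits $g_1,\dots,g_N$. Then some $f\in\bL(z)$ of degree $d$, defined by a holomorphic family, has type II points of exact periods $q_1,\dots,q_N$ with return maps $g_1,\dots,g_N$. Any such $f$ has at most $2d-2$ repelling type II cycles whose return maps are not PCF.
\end{fact}

\subsection{Quadratic differentials}
For a finite set $X\subset\bP^1(\bC)$, let $Q(X)$ be the space of meromorphic quadratic differentials whose poles are simple and lie in $X$. For a collection $\vartheta$ of tangent vectors at the points of $X$, put $\langle\omega,\vartheta\rangle=\sum_{z\in X}\Res_z(\omega\vartheta)$. If $\#X\ge3$, then $\vartheta$ annihilates $Q(X)$ if and only if it is the restriction of a holomorphic vector field on the sphere.

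\begin{fact}[Thurston; see \cite{DH}]\label{fact:thurston}
Let $g$ be a hyperbolic PCF map, and let $X$ be a finite forward invariant set containing its critical values. Then $\mathrm{id}-g_*$ is invertible on $Q(X)$. There are only countably many conjugacy classes of hyperbolic PCF maps.
\end{fact}

\section{Cyclic systems}\label{sec:cyclic}

\subsection{A normal form}
\begin{definition}
A \emph{cyclic system} is an $m$-periodic sequence of maps between Riemann spheres
\[
 G_n:S_n\to S_{n+1},\qquad G_n(z)=\kappa_n+z^{-\delta_n}\qquad(\kappa_n\in\bC,\ \delta_n\ge1),
\]
such that $G_m\circ\cdots\circ G_1$ is a hyperbolic PCF map of degree at least $2$, and the forward orbit of every $\kappa_n\in S_{n+1}$ meets a critical point of some $G_l$.
\end{definition}

Critical points of $G_l$ lie in $\{0,\infty\}$, and $G_l^{-1}(\infty)=\{0\}$. So there is a least $j=j(n)>n$ for which the orbit of $\kappa_n$ arrives at $0\in S_j$. The composition $G_{j(n)-1}\circ\cdots\circ G_{n+1}$, which is the identity if $j(n)=n+1$, has a simple zero at $\kappa_n$. Since $\prod_{n=1}^m\delta_n>1$, we also note that
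\begin{equation}\label{eq:invertible}
 (c_n)\mapsto(c_{n+1}+\delta_nc_n)\quad\text{is an automorphism of }\bC^{\bZ/m\bZ}.
\end{equation}

\begin{lemma}\label{lem:normal}
Let $g=B_r\circ\cdots\circ B_1$ be a hyperbolic PCF composition of bicritical maps with at most $D$ critical values, and put $e=2r-1$. There is a cyclic system with $e<m\le e+D+1$ such that
\begin{enumerate}[{\rm (i)}]
\item $\delta_{2i-1}=\deg B_i$ for $1\le i\le r$, and the other $\delta_n$ equal $1$;
\item the return map on $S_{2i-1}$ is conjugate to the cyclic rotation of $g$ beginning with $B_i$;
\item $j(n)<m$ for $1\le n\le e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_{2i-1}=B_i$, and let the other $G_n$ be the identity. We will mark distinct points $o_n,\infty_n\in S_n$ with $G_n(o_n)=\infty_{n+1}$.

Name the critical points of $B_1$ as $o_1,\infty_1$. Inductively, put $\infty_{2i}=B_i(o_{2i-1})$. If $i<r$, name the critical points of $B_{i+1}$ as $o_{2i+1},\infty_{2i+1}$ in such a way that $\infty_{2i+1}\ne\infty_{2i}$, and put $o_{2i}=\infty_{2i+1}$. Let $V$ be the set of critical values of $g$. Since $2\le\#V\le D$, there are points $w_0,\dots,w_k$, with $k\le D+1$ and consecutive terms distinct, such that
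\[
 w_0=\infty_{e+1},\qquad \{w_0,\dots,w_{k-1}\}=V,\qquad w_k=\infty_1.
\]
Put $m=e+k$, $o_{e+l}=w_l$, and $\infty_{e+l}=w_{l-1}$ for $1\le l\le k$.

In coordinates sending $o_n,\infty_n$ to $0,\infty$, we have $G_n(z)=\kappa_n+\lambda_nz^{-\delta_n}$. Applying \eqref{eq:invertible} to logarithms, we can scale the coordinates so that all $\lambda_n=1$. Each $\kappa_n$ lies in the forward orbit of a critical value of some $B_i$, so its orbit meets a critical point. Finally, let $n\le e$. If the orbit of $\kappa_n$ does not meet $0$ before reaching $S_{e+1}$, then it arrives at a point of $V\setminus\{w_0\}$. This point is $o_{e+l}$ for some $l<k$, which proves (iii).
\end{proof}

\subsection{Infinitesimal rigidity}
The next proof is the usual deduction of transversality from Thurston's contraction principle; compare \cite{Epstein}.

\begin{lemma}\label{lem:rigid}
Consider a first order deformation $(\kappa_n+\epsilon\dot\kappa_n)+(1+\epsilon\dot\lambda_n)z^{-\delta_n}$, $\epsilon^2=0$, of a cyclic system. Suppose that for every $n$, the orbit of $\kappa_n+\epsilon\dot\kappa_n$ still arrives at $0\in S_{j(n)}$. Define $(c_n)$ by $\dot\lambda_n=c_{n+1}+\delta_nc_n$. Then $\dot\kappa_n=c_{n+1}\kappa_n$ for every $n$.
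\end{lemma}

\begin{proof}
After scaling the coordinate on $S_n$ by $1+\epsilon c_n$, we may assume that all $\dot\lambda_n=0$, and we must show that all $\dot\kappa_n=0$. Let $X_n\subset S_n$ be the finite set consisting of $0$, $\infty$, and the points in $S_n$ of the orbits of all the $\kappa_l$. Define tangent vectors $\vartheta_n$ on $X_n$ by requiring that they vanish at $0,\infty$ and satisfy
\begin{equation}\label{eq:theta}
 \vartheta_{n+1}(G_n(z))=G_n'(z)\vartheta_n(z)+\dot\kappa_n\qquad(z\in X_n\setminus\{0,\infty\}).
\end{equation}
This determines them by induction on the time needed to reach $0$. The hypothesis says that $\vartheta_{n+1}(\kappa_n)=\dot\kappa_n$.

Thus $\vartheta_{n+1}-\dot\kappa_n\partial_z$ vanishes at $\kappa_n$ and $\infty$, the only possible critical values of $G_n$. By \eqref{eq:theta} and the residue theorem,
\[
 \langle(G_n)_*\omega,\vartheta_{n+1}\rangle
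 =\langle(G_n)_*\omega,\vartheta_{n+1}-\dot\kappa_n\partial_z\rangle
 =\langle\omega,\vartheta_n\rangle\qquad(\omega\in Q(X_n)).
\]
Going once around and using Fact \ref{fact:thurston}, we see that $\vartheta_n$ annihilates $Q(X_n)$.

If every $X_n$ is $\{0,\infty\}$, then $\kappa_n=0$ and $\dot\kappa_n=\vartheta_{n+1}(0)=0$. Otherwise every $X_n$ has at least three points, because a third point $z\in X_n$ gives distinct points $G_n(z),\kappa_n,\infty\in X_{n+1}$. Then $\vartheta_n=\gamma_nz\partial_z$ for constants $\gamma_n$, so $\dot\kappa_n=\gamma_{n+1}\kappa_n$, and \eqref{eq:theta} gives $\gamma_{n+1}+\delta_n\gamma_n=0$. By \eqref{eq:invertible}, all $\gamma_n$ vanish.
\end{proof}

\subsection{Labels and the closing number}\label{sec:labels}
Fix $D\ge2$. Let $I$ be a set of $2D+3$ \emph{labels} $i$, each having a degree $\delta(i)$. It consists of one \emph{working} label of each degree $1,\dots,D$, two \emph{padding} labels of degree $1$, and $D+1$ \emph{closing} labels of degree $1$.

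Take a cyclic system from Lemma \ref{lem:normal} with all $\delta_n\le D$. For $n\le e$, let $i(n)$ be the working label of degree $\delta_n$. For $e<n\le m$, let the $i(n)$ be distinct closing labels. We then have the following properties.
\begin{enumerate}[(P1)]
\item $\delta(i(n))=\delta_n$, $i(n)\ne i(n+1)$, and $\delta_e\ge2$. The closing labels are used only for $e<n\le m$, each at most once.
\item $j(n)<m$ for $1\le n\le e$.
\item For $0\le n<e$, either $\delta_n\delta_{n+1}\ge2$ or $j(n+1)\le e$.
\end{enumerate}
Let $n^+$ be the least index in $(n,m]$ with the same label as $n$, if there is one. Starting with $\alpha_{m+1}=1$, define numbers by descending induction:
\begin{align}
 \delta_n\alpha_n+\alpha_{n+1}&=
 \begin{cases}\delta_n\alpha_{n^+}-\beta_{j(n^+)}&\text{if $n^+$ exists},\\ 0&\text{otherwise},\end{cases}\label{eq:alpha}\\
 \beta_n&=
 \begin{cases}\alpha_{n+1}/\delta_n&\text{if }e\le n<m,\\ \beta_{j(n+1)}/(\delta_n\delta_{n+1})&\text{if }n<e.\end{cases}\label{eq:beta}
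\end{align}
We call $\theta=\alpha_1$ the \emph{closing number}. The condition $\theta\ne1$ will allow us to close a chain of type II points into a cycle.

\begin{lemma}\label{lem:pad}
Every member of $\cB_D$ is a return map of a labeled cyclic system satisfying {\rm (P1)--(P3)} and $\theta\ne1$.
\end{lemma}

\begin{proof}
Apply the above to a cyclic rotation with at most $D$ critical values, and suppose that $\theta=1$. Insert four copies of $z\mapsto1/z$ before $G_1$, indexed by $-3,-2,-1,0$ and labeled alternately by the two padding labels. This does not change the return maps. The new indices have $j(n)=n+1$, so (P1)--(P3) hold after renumbering.

Before renumbering, the $\alpha_n,\beta_n$ with $n\ge1$ are unchanged. We have $|\beta_n|=1$ for $e<n<m$, and hence $|\beta_n|\le1/2$ for $n\le e$, by (P3) and induction. Now \eqref{eq:alpha} gives
\[
 \alpha_0=-1,\quad\alpha_{-1}=1,\quad\alpha_{-2}=-2-\beta_1,\quad\alpha_{-3}=3+\beta_1-\beta_0\ge2,
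\]
and $\alpha_{-3}$ is the new closing number.
\end{proof}

\section{A family of rational functions}\label{sec:family}

Fix $D$ and $\cE$ as in Theorem \ref{thm:real}, and put $b=D!$.

\subsection{Formal parameters}
We need to record both the order and the leading coefficient of a scaling factor. Let $y$ be a complex variable, and let $\Gamma$ be the $\bZ[1/b]$-module of pairs $x=(x^\circ,\varphi)$, where $x^\circ\in\bZ[1/b]$ and $\varphi$ is a complex affine function of $y$. Put
\[
 t^x=\exp(\varphi(y))\,t^{x^\circ}.
\]
We call $x^\circ$ the \emph{order} and $\varphi'$ the \emph{slope} of $x$. We write $x\approx x'$ if both the orders and the slopes agree. A number $s\in\bZ[1/b]$ is identified with $(s,0)$.

Let $u=(u_i)_{i\in I}$ be formal variables, let $\mathcal O$ be the ring of entire functions of $y$, and set
\[
 \cA_0=\bigcup_{N\ge1}\bC[[t^{1/N},u]]\ \subset\ \cA=\bigcup_{N\ge1}\mathcal O[[t^{1/N},u]].
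\]
In either ring, $\fn$ is the ideal generated by the positive powers of $t$, and $\fm=\fn+(u)$.

A rational function $F(z)$ is \emph{regular at} $a\in\bC$ if $F=A_1/A_2$ with $A_1,A_2\in\cA[z]$, where the reductions $\bar A_1,\bar A_2$ modulo $\fm$ lie in $\bC[z]$ and $\bar A_2(a)\ne0$. Its \emph{reduction} is $\bar F=\bar A_1/\bar A_2$. Note that reductions are required to be independent of $y$. If $F$ is regular at $a$ and $F_1$ is regular at $\bar F(a)$, then $F_1\circ F$ is regular at $a$ with reduction $\bar F_1\circ\bar F$.

A \emph{substitution} replaces the $u_i$ by elements of $\fm$. It preserves regularity, reductions, and congruences modulo $\fn$. Each substitution is applied to all objects constructed so far, without a change of notation.

\subsection{The family}
Choose a large power $q_0$ of $b$, and put $p_0=0$. Choose integers $q_i\in(q_0/b,q_0)$ and $p_i>q_0$ for $i\in I$, and $s_g>q_0$ for $g\in\cE$, so that the following closed intervals $J$ are at mutual distance at least $2$. To each of them we attach a model $\phi_J$, depending on parameters $v=(v_i)_{i\in I}$:
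\[
\begin{array}{c|c}
 J&\phi_J(z)\\ \hline
 [0,q_0/b]&z^b(1-z)\\
 \{q_i\},\ i\in I\sqcup\{0\}&t^{p_i}(t^{-q_i}z-1)\\
 {[p_i,p_i+1]},\ i\in I&v_i+(t^{p_i+1}/z)^{\delta(i)}\\
 \{s_g\},\ g\in\cE&t^{s_g}g(t^{-s_g}z)
\end{array}
\]
For a large integer $N$, define
\[
 f=f_v=\sum_J\phi_J\chi_J,\qquad
 \chi_{[s,s']}(z)=\frac1{1+(z/t^{s-1})^N+(t^{s'+1}/z)^N}.
\]

\begin{lemma}\label{lem:family}
If $N$ is large enough, then the following hold for every $v\in\fm^I$.
\begin{enumerate}[{\rm (i)}]
\item $f$ is regular on $\bC^*$ with reduction $\rho(z)=z^b(1-z)$.
\item For $i\in I\sqcup\{0\}$ and $k\ge1$, the function $t^{-p_i}f^{k+1}(t^{q_i/b^k}z)$ is regular on $\bC^*$ with reduction $z^{b^k}-1$.
\item For $i\in I$ and $0<x^\circ\le1$, the function $t^{-\delta(i)(1-x)}\bigl(f(t^{p_i+x}z)-v_i\bigr)$ is regular on $\bC^*$ and congruent to $z^{-\delta(i)}$ modulo $\fn$.
\item For $g\in\cE$, the function $t^{-s_g}f(t^{s_g}z)$ has reduction $g$.
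\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $x^\circ\in J$ and $J'\ne J$. Both $\chi_J(t^xz)-1$ and $\chi_{J'}(t^xz)$ are $t^{N-1}$ times a function regular on $\bC^*$. Each model, evaluated at $t^xz$, becomes regular on $\bC^*$ after multiplication by $t^C$, where $C$ is independent of $N$ and $x$. (When $J=\{s_g\}$, we take $x=s_g$ and omit the poles of $g$.) So $f(t^xz)-\phi_J(t^xz)$ is $t^{N-C-1}$ times a regular function. This gives (i), (iii), and (iv) for large $N$. It also shows that $t^{-bs}f(t^sz)$ has reduction $z^b$ for $0<s\le q_0/b$, and that $t^{-p_i}f(t^{q_i}z)$ has reduction $z-1$. Composing these gives (ii).
\end{proof}

We fix such an $N$. The degree of $f_v$ is then bounded in terms of $D$ and $\cE$.

\subsection{Steering the free values}
\begin{definition}
Let $r,R\in\Gamma$ with $0<R^\circ\le\delta(i)$. We say that $v_i$ is \emph{at $r$ with reserve $R$} if, for some $\ell\ge0$, the function
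\begin{equation}\label{eq:P}
 P(z)=t^{-r}f^\ell\bigl(v_i+t^{\delta(i)-R}z\bigr)
\end{equation}
is regular at $0$, with $P(0)=u_i$ and $\bar P'(0)=1$.
\end{definition}

Geometrically, a disk around $v_i$ is mapped univalently onto $\{|z|<|t^r|\}$, and the image of $v_i$ in that disk is still free. For the initial choice $v=u$, each $v_i$ is at $0$ with reserve $\delta(i)$.

\begin{lemma}\label{lem:steer}
Let $v_i$ be at $r$ with reserve $R$. Let $a\in\bC$ and $0<\eta^\circ<R^\circ$, and make the substitution $u_i\mapsto t^\eta(a+u_i)$.
\begin{enumerate}[{\rm (i)}]
\item The function $T(z)=t^{-\eta}P(t^\eta z)$ is regular on $\bC$, and $T(z)\equiv a+u_i+P'(0)z$ modulo $\fn$. If $0<\eta_1^\circ<\eta^\circ$, then $t^{-\eta_1}P(t^{\eta_1}z)$ is regular on $\bC$ with reduction $z$.
\item Suppose that, before the substitution, some $F(z)=t^{-r'}f^{\ell'}(t^{r+\eta}z)$ is regular at $a$, and that $\bar F$ has a simple zero there. Then, after a further substitution for $u_i$ alone, $v_i$ is at $r'$ with reserve $\approx R-\eta$.
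\end{enumerate}
\end{lemma}

\begin{proof}
Write $P(z)=P(0)+zW(z)$, where $W$ is regular at $0$ and $W(0)=P'(0)$. Then $T(z)=a+u_i+zW(t^\eta z)$, and the same computation applies to $\eta_1$. This proves (i).

After the substitution, the coefficients of $F$ depend on $u_i$ only through $t^\eta u_i$. Hence $F(T(0))=F(a+u_i)$ lies in $\fm$, and its derivative in $u_i$ is congruent to $\bar F'(a)\in\bC^*$ modulo $\fm$. By the formal inverse function theorem, we may take it as the new $u_i$. The function $F(T(z/\bar F'(a)))$ then has the form \eqref{eq:P} required in (ii).
\end{proof}

We refer to the operation in (ii) as \emph{steering} $v_i$ to $r'$. It does not affect the positions and reserves of the other values. Call $r\in\Gamma$ an \emph{exit} if some $f^\ell(t^rz)$ is regular outside a finite set and has non-constant reduction. Exits remain exits under substitutions.

\begin{lemma}\label{lem:exit}
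Let $v_i$ be at $r$ with reserve $R$.
\begin{enumerate}[{\rm (i)}]
\item If $r=0$, then $p_i+R/\delta(i)$ is an exit.
\item If $r+h$ is an exit and $0<h^\circ<R^\circ$, then $v_i$ can be steered to $0$ with reserve $\approx R-h$.
\item If $r=0$ and $i'\in I$, then $v_i$ can be steered to $p_{i'}$ with a reserve $R_1$ having the same slope as $R$ and any prescribed order in $\bZ[1/b]\cap(0,R^\circ)$. Moreover, we can arrange that $p_i+(R_1+\eta)/\delta(i)$ is an exit, where $\eta$ has slope $0$ and arbitrarily small positive order.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), compose \eqref{eq:P} with the function in Lemma \ref{lem:family}(iii) for $x=R/\delta(i)$.

For (ii), note that the finite critical points of $\rho$ lie in the forward invariant set $[0,1)$, and that $1$ is a non-periodic simple zero of $\rho$. So the set $Z=\bigcup_{k\ge0}\rho^{-k}(1)\subset\bC^*$ is infinite, and each of its points is a simple zero of an iterate of $\rho$. Choose $a$ at which $f^\ell(t^{r+h}z)$ is regular, and at which its reduction has non-zero derivative and a value in $Z$. After composing with an iterate of $f$, we can apply Lemma \ref{lem:steer}(ii).

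For (iii), use Lemma \ref{lem:family}(ii) and Lemma \ref{lem:steer}(ii) with $a=1$. They allow us to steer from $0$ to $p_{i'}$ at the cost $\approx q_{i'}/b^k$, and from $0$ to $0$ at the cost $\approx q_0/b^k$, for any $k\ge1$ that leaves a positive reserve. Every positive element of $\bZ[1/b]$ is a finite sum of numbers $q_0/b^k$. So we can make finitely many moves of the second kind and finish with an arbitrarily cheap move of the first kind. The required exit is given by (i) just before the last move.
\end{proof}

The following operation creates one map of a cyclic system.

\begin{lemma}\label{lem:pass}
Put $\delta=\delta(i)$. Let $v_i$ be at $p_{i'}$ with reserve $\delta x+x'$, where $x,x'$ have positive orders, and let $\kappa\in\bC$. Make the substitution of Lemma \ref{lem:steer} with $a=\kappa$ and $\eta=x'$.
\begin{enumerate}[{\rm (i)}]
\item The function $\Phi(z)=t^{-p_{i'}-x'}f^{\ell+1}(t^{p_i+x}z)$ is regular on $\bC^*$, and
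\[
 \Phi(z)\equiv T(0)+P'(0)z^{-\delta}\pmod\fn,\qquad\bar\Phi(z)=\kappa+z^{-\delta}.
\]
\item If, now or after further substitutions, $p_{i'}+x'-s$ is an exit and $0<s^\circ<x'^\circ$, then $p_i+x+s/\delta$ is an exit.
\end{enumerate}
\end{lemma}

\begin{proof}
Compose the functions in Lemma \ref{lem:steer}(i) with those in Lemma \ref{lem:family}(iii). This gives (i). Taking $\eta_1=x'-s$, it also shows that $t^{-p_{i'}-x'+s}f^{\ell+1}(t^{p_i+x+s/\delta}z)$ is regular on $\bC^*$ with reduction $z^{-\delta}$, which gives (ii).
\end{proof}

\section{Proof of Theorem \ref{thm:real}}\label{sec:real}

We say that $v$ is \emph{ready} if it has entries in $\cA_0$ and every $v_i$ is at $0$ with a reserve of slope $0$. The main step is to add one cycle and return to a ready state.

\begin{proposition}\label{prop:stage}
Let $v$ be ready, and let $(G_n)$ be a labeled cyclic system satisfying {\rm (P1)--(P3)} and $\theta\ne1$. After a substitution, $v$ is ready again, and there are $x_n\in\Gamma$ of slope $0$ and integers $\ell_n\ge0$, indexed by $\bZ/m\bZ$, such that
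\begin{equation}\label{eq:Phi}
 \Phi_n(z)=t^{-r_{n+1}}f^{\ell_n+1}(t^{r_n}z),\qquad r_n=p_{i(n)}+x_n,
\end{equation}
has reduction $G_n$. The orders of $x_1,\dots,x_e$ are distinct, and each $\delta_nx_n^\circ$ lies strictly between the orders of the new and the old reserve of $v_{i(n)}$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:stage}}
Put $C=D+2$. Choose a positive $\varepsilon\in\bZ[1/b]$ such that $C^{e+1}\varepsilon$ is less than the order of every reserve. We will arrange that $x_n^\circ=a_n$, where
\[
 a_n=C^n\varepsilon\quad(1\le n\le e),\qquad a_n=\varepsilon\quad(e<n\le m),\qquad a_{m+1}=a_1.
\]
These numbers satisfy
\begin{equation}\label{eq:budget}
 \delta_na_n+a_{n+1}<C^{e+1}\varepsilon\quad(n\le m),\qquad
 \delta_na_n+a_{n+1}<a_{n+2}-2\varepsilon\quad(n\le e-2).
\end{equation}
In Steps 1 and 2 we construct an open chain ending at $r_{m+1}=p_{i(1)}+x_{m+1}$, where $x_{m+1}=(a_1,y)$. We also construct exits $r_n+h_n$ for $n<m$. The slopes of $x_n$ and $h_n$ will be $\alpha_n$ and $\beta_n$, and we will have
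\begin{equation}\label{eq:h}
 0<h_n^\circ\le\tfrac32\varepsilon\quad(e<n<m),\qquad 0<h_n^\circ\le\tfrac34\varepsilon\quad(n\le e).
\end{equation}

\smallskip\noindent{\bfseries Step 1: the indices $e<n\le m$.}
By Lemma \ref{lem:exit}(iii) and \eqref{eq:budget}, steer each $v_{i(n)}$ to $p_{i(n+1)}$ with a reserve $R_n$ of order $a_n+a_{n+1}$. Do this so that $p_{i(n)}+R_n+\eta_n$ is an exit with $0<\eta_n^\circ\le\varepsilon/2$. Nothing depends on $y$ so far. We refer to the variables $u_i$ at this moment as the \emph{old variables}.

Define $x_n=R_n-x_{n+1}$ for $n=m,\dots,e+1$, and apply Lemma \ref{lem:pass} with $\kappa=\kappa_n$. We obtain $\Phi_n$ as in \eqref{eq:Phi}, and we denote the corresponding function $T$ by $T_n$. Thus $T_n(0)=\kappa_n+u_{i(n)}$. These variables $u_{i(n)}$ are left untouched until Step 3. For $n<m$, put $h_n=x_{n+1}+\eta_n$. Then $r_n+h_n$ is an exit, and the orders and slopes are as announced.

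\smallskip\noindent{\bfseries Step 2: the indices $n=e,e-1,\dots,1$.}
When we come to $n$, the value $v_{i(n)}$ is at $0$. If $n^+$ does not exist, it has its original reserve. Otherwise, by \eqref{eq:reserve} below for $n^+$, its reserve is $\approx\delta_nx_{n^+}-h_{j(n^+)}$, where $n^+\ge n+2$. In both cases, \eqref{eq:budget} and \eqref{eq:h} allow us to steer it to $p_{i(n+1)}$ with a reserve $R_n$ of order $\delta_na_n+a_{n+1}$. Define $x_n$ by
\[
 \delta_nx_n+x_{n+1}=R_n.
\]
Its slope is $\alpha_n$ by \eqref{eq:alpha}. Apply Lemma \ref{lem:pass} with $\kappa=\kappa_n$ to obtain $\Phi_n$ and $T_n$.

Put $j=j(n)$, so that $n<j<m$ by (P2). The function $F=\Phi_{j-1}\circ\cdots\circ\Phi_{n+1}$ was constructed before the last substitution. It is regular at $\kappa_n$, and $\bar F$ has a simple zero there. By Lemma \ref{lem:steer}(ii), $v_{i(n)}$ is now at $r_j$ with reserve $\approx\delta_nx_n$. Using the exit $r_j+h_j$, we steer it back:
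\begin{equation}\label{eq:reserve}
 v_{i(n)}\text{ is at $0$ with reserve}\approx\delta_nx_n-h_{j(n)}.
\end{equation}
This last steering puts the previous variable $u_{i(n)}=F(T_n(0))$ into $\fn$.

It remains to find $h_n$. For $n=e$, the exit in Lemma \ref{lem:exit}(iii) gives $h_e=(x_{e+1}+\eta)/\delta_e$, where $\eta$ has slope $0$ and $0<\eta^\circ\le\varepsilon/2$. For $n<e$, Lemma \ref{lem:exit}(i) and \eqref{eq:reserve} for $n+1$ give an exit $r_{n+1}-s$ with $s\approx h_{j(n+1)}/\delta_{n+1}$. Lemma \ref{lem:pass}(ii) then gives an exit $r_n+h_n$ with
\begin{equation}\label{eq:derived}
 h_n\approx h_{j(n+1)}/(\delta_n\delta_{n+1}).
\end{equation}
The slope of $h_n$ is $\beta_n$ by \eqref{eq:beta}, and \eqref{eq:h} follows from $\delta_e\ge2$ and (P3).

\smallskip\noindent{\bfseries Step 3: closing the chain.}
The element $x_{m+1}-x_1$ has order $0$ and slope $1-\theta\ne0$. So for a unique $y_0\in\bC$,
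\[
 t^{x_{m+1}-x_1}=\exp((1-\theta)Y),\qquad Y=y-y_0,
\]
with the exponent vanishing at $y_0$. Expand everything in $Y$, and work over the local ring $\cA'=\bigcup_N\bC[[t^{1/N},u,Y]]$, taking reductions modulo its maximal ideal. Multiply $\Phi_m$ and $T_m$ by $\exp((1-\theta)Y)$. Then \eqref{eq:Phi} holds with cyclic indices. Write
\[
 \Phi_n(z)\equiv k_n+\lambda_nz^{-\delta_n}\pmod\fn,\qquad k_n=T_n(0),
\]
and set $E_n=\Phi_{j(n)-1}\circ\cdots\circ\Phi_{n+1}(k_n)$. Every $E_n$ lies in the maximal ideal, and $E_n\in\fn$ for $n\le e$ by Step 2. Let $I'=I\setminus\{i(n):e<n\le m\}$.

\begin{claim}
The $\#I$ elements $E_n$ $(e<n\le m)$ and $u_i$ $(i\in I')$ have linearly independent differentials in $(u,Y)$ at $t=u=Y=0$.
\end{claim}

\begin{proof}
Let $\partial$ be a tangent vector in the variables $(u,Y)$ which annihilates these elements. It then annihilates every $E_n$. By Lemma \ref{lem:rigid}, there are numbers $c_n$, depending linearly on $\partial$, such that
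\begin{equation}\label{eq:c}
 \partial\lambda_n=c_{n+1}+\delta_nc_n,\qquad\partial k_n=c_{n+1}\kappa_n.
\end{equation}
There are $\#I+1$ variables, so it suffices to show that $c_{e+1}=0$ implies $\partial=0$.

Each old variable now either lies in $\fn$ or is still one of the $u_i$ with $i\in I'$. So $\partial$ annihilates all old variables, and hence also the coefficients $P'(0)$ arising in Step 1. It follows that
\begin{gather*}
 \partial\lambda_n=0,\quad\partial k_n=\partial u_{i(n)}\qquad(e<n<m),\\
 \partial\lambda_m=(1-\theta)\partial Y,\quad\partial k_m=(1-\theta)\kappa_m\partial Y+\partial u_{i(m)}.
\end{gather*}
Suppose that $c_{e+1}=0$. Then \eqref{eq:c} gives $c_{e+1}=\dots=c_m=0$, $c_1=(1-\theta)\partial Y$, and $\partial u_{i(n)}=0$ for $e<n\le m$. So $\partial$ annihilates all the $u_i$. For $n\le e$, we have $\lambda_n\equiv1$ modulo $\fn+(u)$ identically in $y$, because the reductions in Step 2 are independent of $y$. Thus $\partial\lambda_n=0$, and \eqref{eq:c} gives $c_e=\dots=c_1=0$. Since $\theta\ne1$, we get $\partial Y=0$.
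\end{proof}

By the Claim and the formal inverse function theorem, there is a continuous local homomorphism $\cA'\to\cA_0$ which fixes the powers of $t$ and the $u_i$ for $i\in I'$, and sends $E_n$ to $u_{i(n)}$ for $e<n\le m$. Apply it. Each $t^x$ becomes $t^{x(y_0)}$ times an element of $1+\fm$. We may therefore replace each exponent by its value at $y_0$, keeping all reductions and exits. (We also rescale the $u_{i(n)}$ by the corresponding units.) The function $\Phi_{j(n)-1}\circ\cdots\circ\Phi_{n+1}\circ T_n$ now shows that, for $e<n\le m$,
\[
 v_{i(n)}\text{ is at }r_{j(n)}\text{ with a reserve of order }\varepsilon.
\]

\smallskip\noindent{\bfseries Step 4: recovering the closing labels.}
Call $j\in\bZ/m\bZ$ \emph{cheap} if there is an exit $r_j+h$ with $0<h^\circ\le3\varepsilon/4$. The indices $1,\dots,e$ are cheap by \eqref{eq:h}. So is $m$, by the argument for \eqref{eq:derived} and (P3) with $n=0$.

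Let $e<n\le m$, and suppose that $j(n)$ is cheap. Lemma \ref{lem:exit}(ii) lets us steer $v_{i(n)}$ to $0$ with a reserve of order at least $\varepsilon/4$. After that, $n-1$ is cheap by Lemmas \ref{lem:exit}(i) and \ref{lem:pass}(ii). Repeat this as long as possible, and let $\Sigma\subset\{e+1,\dots,m\}$ be the set of indices left over.

If $n\in\Sigma$, then $j(n)$ is not cheap. Hence, modulo $m$, we have $e<j(n)<m$ and $j(n)+1\in\Sigma$. The orbit of $\kappa_n$ avoids $\{0,\infty\}$ until it passes through
\[
 0\in S_{j(n)},\qquad\infty\in S_{j(n)+1},\qquad\kappa_{j(n)+1}.
\]
Repeating the argument, we see that this orbit meets $\{0,\infty\}$ only in spheres $S_l$ with $\delta_l=1$. So it never meets a critical point, contrary to the definition of a cyclic system. Therefore $\Sigma$ is empty, and $v$ is ready.

The composite of all our operations is a substitution in $\cA_0$. The assertions about orders hold because $x_n^\circ=a_n$ and every steering strictly decreases the order of the reserve. \qed

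\subsection{Passage to a complex sequence}
By Fact \ref{fact:thurston}, there is a sequence $g_1,g_2,\dots$ in which every member of $\cB_D$ occurs infinitely often. Start with $v=u$, and apply Lemma \ref{lem:pad} and Proposition \ref{prop:stage} to $g_1,g_2,\dots$ in turn. Later substitutions preserve the identities \eqref{eq:Phi} and their reductions. Setting $u=0$ after the $K$-th stage gives a function $f^{(K)}\in\bL(z)$.

Consider the $k$-th stage, where $k\le K$. Let $\xi_n$ be the type II point corresponding to the disk $\{|z|\le|t^{r_n}|\}$. By \eqref{eq:Phi}, the $(\ell_n+1)$-th iterate of $f^{(K)}$ sends $\xi_n$ to $\xi_{n+1}$ with tangent map $G_n$. By Lemma \ref{lem:family}(iii), the local degree of $f^{(K)}$ at $\xi_n$ is already $\delta_n$. So it is $1$ at all the intermediate points. The $\xi_n$ with $\delta_n>1$ are distinct, and hence the cycle has exact period $\pi_k=\sum_{n=1}^m(\ell_n+1)$. Its return map at one of the $\xi_n$ is conjugate to $g_k$. By the last assertion of Proposition \ref{prop:stage}, cycles from different stages have different points of local degree greater than $1$, so they are disjoint. They are also disjoint from the fixed points in Lemma \ref{lem:family}(iv), which we add to the list as cycles of period $1$.

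We thus have M\"obius maps $M_k$, whose coefficients are finite sums of rational powers of $t$, with the following property. For given $k,k',\ell$ and all large $K$, the reduction of
\begin{equation}\label{eq:frames}
 M_{k'}^{-1}\circ(f^{(K)})^\ell\circ M_k
\end{equation}
is $g_k$ if $k'=k$ and $\ell=\pi_k$, and it is constant if $k'\ne k$ or $\pi_k\nmid\ell$.

Represent $f_v$ by a pair of homogeneous polynomials of a fixed degree $d_0$. Then \eqref{eq:frames} defines a point of $\bP^{2d_0^\ell+1}(\bL)$. Each of the above conditions says that this point reduces into a compact subset of $\bP^{2d_0^\ell+1}(\bC)$, namely the set of pairs which become $g_k$, or become constant, after a common factor is canceled. Enumerate these countably many conditions.

For each $n$, choose $K$ so that the first $n$ conditions hold. They still hold if the $v_i$ are replaced by sufficiently long finite truncations. Now give $t$ so small a positive real value that each of the $n$ resulting complex points is within distance $1/n$ of its compact set. This defines a complex rational map $f_n$ and M\"obius maps $M_{k,n}$. Pass to a subsequence along which $\deg f_n$ is constant and all these points converge. Convergence of coefficients implies locally uniform convergence away from the zeros of the limiting common factor. Hence the $(M_{k,n})_n$ are pairwise dynamically independent rescalings, of periods $\pi_k$ and with limits $g_k$. \qed

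\section{Proof of Theorem \ref{thm:obs}}\label{sec:obs}

Let $f\in\bL(z)$ be of degree $d$ and defined by a holomorphic family. Critical points and critical values of $f$ will mean classical ones.

\subsection{Critical values of return maps}
\begin{proposition}\label{prop:cv}
Every repelling type II cycle of $f$ contains a point whose return map has at most $2d-1$ critical values.
\end{proposition}

\begin{proof}
Let $O$ be the cycle, let $q=\#O$, and let $\xi$ be an end point of the tree spanned by $O$. At most one direction at $\xi$ contains points of $O$. Let $\vec w$ be a critical value of the return map with $U(\vec w)\cap O=\emptyset$. There is an orbit of directions $\vec w_0,\dots,\vec w_q=\vec w$ in which some $\vec w_l$, $l<q$, is critical for $f_*$. By Fact \ref{fact:tame}, there is a largest $i\in\{1,\dots,q\}$ such that $U(\vec w_i)$ contains a critical value of $f$, and $f^{q-i}$ maps $U(\vec w_i)$ bijectively onto $U(\vec w)$. In particular, $U(\vec w_i)\cap O=\emptyset$.

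The disk $U(\vec w_i)$ determines $i$ through its boundary point, so it determines $\vec w$. Two open disks which have their boundary points in $O$ and do not meet $O$ are equal or disjoint. Since $f$ has at most $2d-2$ critical values, there are at most $2d-2$ such directions $\vec w$.
\end{proof}

\subsection{Exceptional cycles}
\begin{proposition}\label{prop:exceptional}
The number of repelling type II cycles of $f$ having a return map outside $\cB_{2d-1}$ is bounded in terms of $d$.
\end{proposition}

\begin{proof}
If the tangent map of $f$ at a type II point has at least three critical points, then by Fact \ref{fact:tame} that point is a branch point of the tree spanned by the critical points of $f$. Discard the cycles through these at most $2d-4$ points. Discard also the at most $2d-2$ cycles with non-PCF return maps (Fact \ref{fact:kiwi}). Along a remaining cycle, each tangent map is M\"obius or is bicritical of degree at most $d$. By Proposition \ref{prop:cv}, it only remains to bound the number of cycles whose return maps are PCF but not hyperbolic.

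Let $\xi$ lie in such a cycle. Some critical orbit of its return map lands on a repelling periodic direction $\vec w$. Let $F$ be an iterate of $f$ fixing $\xi$ and $\vec w$, and let $\lambda\in\bC$, $|\lambda|>1$, be the multiplier of $F_*$ at $\vec w$.

\smallskip\noindent{\bfseries Case 1.} Suppose that $\vec w$ is good for $F$. Then $U(\vec w)$ is a periodic Fatou component with boundary $\{\xi\}$. Along the orbit of the critical direction up to $\vec w$, consider the last disk containing a critical value of $f$. By Fact \ref{fact:tame}, that critical value is eventually mapped into $U(\vec w)$. A critical orbit enters at most one cycle of Fatou components, so at most $2d-2$ cycles arise in this case.

\smallskip
From now on, suppose that $\vec w$ is bad for $F$. By Fact \ref{fact:arc}, there is a maximal arc $[\xi,\zeta]$ in the direction $\vec w$ which is fixed pointwise by $F$, with local degree $1$ in its interior. At each interior type II point, $F_*$ is conjugate to $z\mapsto\lambda z$, so it fixes only the two directions along the arc. The arc therefore cannot branch, even if $F$ is replaced by an iterate. Thus $\xi$ is determined by any interior type II point, as the end of the arc in the direction of multiplier $\lambda^{-1}$. If $\zeta$ is of type II, then $\xi$ is likewise determined by the direction of the arc at $\zeta$. By maximality, $\zeta$ is either a repelling type II point or an end point of $\sP^1$.

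\smallskip\noindent{\bfseries Case 2.} Suppose that $\zeta$ is a repelling type II point. The direction of the arc at $\zeta$ has multiplier $\lambda^{-1}$. So the return map at $\zeta$ has an attracting cycle which is not superattracting, and it is not PCF. There are at most $2d-2$ possibilities for the cycle of $\zeta$. Each carries at most $2d-1$ attracting cycles of directions, by Proposition \ref{prop:cv} and Fatou's theorem that every attracting cycle attracts a critical value. So at most $(2d-2)(2d-1)$ cycles arise in this case.

\smallskip\noindent{\bfseries Case 3.} Suppose that $\zeta$ is an end point of $\sP^1$. Then $U(\vec w)$ is the union of $(\xi,\zeta]$ and the disks branching off this arc. Since $F(U(\vec w))=\sP^1$, one of these disks, say $U(\vec v)$ attached at $\zeta'$, is bad for $F$. By Fact \ref{fact:tame}, some $U(f^i_*\vec v)$ contains a critical value of $f$. The directions $f^i_*\vec v$ are pairwise distinct and are based at finitely many points, so there is a last such $i$. From then on the disks are mapped bijectively, and the orbit of this critical value accumulates exactly on the cycle of $\zeta'$. That cycle determines the cycle of $\xi$. So at most $2d-2$ cycles arise in this case.
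\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
Suppose that a sequence in $\Rat_d$ has infinitely many pairwise non-conjugate rescaling limits outside $\cB_{2d-1}$. Either infinitely many periods occur, or one period occurs infinitely often. A cycle of period $q$ has at most $q$ non-conjugate return maps. So in either case, applying Fact \ref{fact:kiwi} to a sufficiently large finite set of these rescalings contradicts Proposition \ref{prop:exceptional}.
\end{proof}

\end{document}
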